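\documentclass{amsart}
\usepackage[top=1.2in,bottom=1.2in,left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{crllr}[thrm]{Corollary}
\newtheorem{prpstn}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{xmpl}[thrm]{Example}
\newtheorem{rmrk}[thrm]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Hydrodynamic limit with small cross-diffusion]{Hydrodynamic limit for systems with small cross-diffusion and no detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
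We consider several species of particles on a lattice, whose jump rates are a finite-range perturbation of size $\epsilon$ of those of independent random walks and satisfy the gradient condition. We assume neither reversibility nor attractiveness, and nothing about the invariant measures. Let the dimension be at least three, or arbitrary for a single species, and let $\epsilon$ be below a threshold which does not depend on the size of the system. We classify the translation invariant stationary states, and we prove that the particle densities converge to the solution of a cross-diffusion system, at an algebraic rate and uniformly in time. The usual mean-field closure is shown to be correct up to an error of order $\epsilon^2\log(1/\epsilon)$. The main tool is a pointwise energy inequality for the response of the system to the addition of one particle.
\end{abstract}

\subjclass{60K35, 82C22, 35K55, 35Q92}
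\keywords{Cross diffusion, Hydrodynamic limit, Non-reversible particle systems}
\maketitle

\section{Introduction}

\subsection{Background and motivation}

Weakly interacting populations are often modelled by cross-diffusion systems whose diffusion matrix is diagonal and independent of the densities, up to a correction of size $\epsilon$. Alasio, Bruna and Capdeboscq \cite{ABC} showed that for small $\epsilon$ such systems are well posed and depend continuously on their nonlinearities. They need no entropy structure, because the linear part absorbs the coupling. Their estimates compare one continuum model with another. The models themselves come from particle systems through a formal closure; on a lattice, one usually treats different sites as independent. Two questions therefore come before any such comparison. Does the particle system have a continuum limit when $\epsilon$ is fixed? If so, how large is the error made by the closure?

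We answer both questions for a class of lattice systems whose interactions need not be reciprocal. Let $\T_N=(\Z/N\Z)^d$, and let $\eta_s(x)\in\mathbb N$ be the number of particles of species $s\in\{1,\dots,m\}$ at the site $x$. Write $\tau_x\eta=\eta(x+\cdot)$. A \emph{jump} $j=(s,x,e)$, with $e\in\{\pm e_1,\dots,\pm e_d\}$, moves one particle of species $s$ from $x$ to $x+e$ and produces the configuration $\eta^j$. The generator is
\begin{equation}\label{eq:L}
LU(\eta)=\sum_j c_j(\eta)\,[U(\eta^j)-U(\eta)],\qquad
c_j(\eta)=D_s\eta_s(x)+\epsilon\,a_{s,e}(\tau_x\eta),
\end{equation}
where $D_s>0$ and the $a_{s,e}$ are local functions. For $\epsilon=0$ the particles are independent. We impose the \emph{gradient condition} \cite{Spohn,KL}: there are local functions $h_s^{\alpha\beta}$, $1\le\alpha,\beta\le d$, such that
\begin{equation}\label{eq:grad}
a_{s,e_\alpha}(\eta)-a_{s,-e_\alpha}(\tau_{e_\alpha}\eta)=\sum_\beta\big[h_s^{\alpha\beta}(\eta)-h_s^{\alpha\beta}(\tau_{e_\beta}\eta)\big].
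\end{equation}

\begin{xmpl}[Repulsive random walks]\label{ex:skt}
Let $a_{s,e}(\eta)=\sum_{r\ne s}\gamma_{sr}\one\{\eta_s(0)\ge1,\ \eta_r(0)\ge1\}$ with $\gamma_{sr}\ge0$. Then \eqref{eq:grad} holds with $h_s^{\alpha\beta}=\delta_{\alpha\beta}a_{s,e}$. Treating the occupation numbers as independent Poisson variables gives
\begin{equation}\label{eq:skt}
\partial_tu_s=\Delta\Big(D_su_s+\epsilon\sum_{r\ne s}\gamma_{sr}(1-\mathrm e^{-u_s})(1-\mathrm e^{-u_r})\Big),
\end{equation}
which at low density is the system of Shigesada, Kawasaki and Teramoto \cite{SKT}. The particle model is a zero-range process with several species. The known product stationary measures \cite{GS} require a compatibility relation between the rates, which fails if, say, $\gamma_{12}>0=\gamma_{21}$. For three species with equal $D_s$ that repel each other cyclically, the diffusion matrix of \eqref{eq:skt} has non-real eigenvalues at $u_1=u_2=u_3>0$, so there is no gradient-flow structure either.
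\end{xmpl}

\begin{xmpl}[Sensing at a distance and anisotropy]
Condition \eqref{eq:grad} holds whenever $a_{s,e}=a_{s,-e}$. The motility of a particle may thus depend on all the species in its neighbourhood, and differently along each axis. Anisotropic conservative dynamics without detailed balance are expected to have stationary states with power-law correlations \cite{GLMS}, for which no formula is available.
\end{xmpl}

The standard methods for hydrodynamic limits \cite{GPV,Yau,KL} start from a known family of invariant measures. This is also the case for the results on several species in \cite{Quastel,GS,DSZ}, and for recent quantitative work such as \cite{GGM,MM,LS}. Derivations of cross-diffusion systems that avoid this assumption let the number of particles within interaction range tend to infinity, see for example \cite{CDHJ,BMM}. With a fixed interaction and unknown stationary states, one has relied on an order or a contraction that holds pathwise, as for attractive systems \cite{BGRS} and monotone interface dynamics \cite{CDS}. Bricmont and Kupiainen \cite{BK} used a renormalisation group to prove diffusion for weakly coupled maps. To our knowledge, neither the hydrodynamic limit nor the uniqueness of the stationary state of given density was known for \eqref{eq:L} at fixed $\epsilon>0$, outside special choices of the rates.

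\subsection{Outline of the results}

Let $\one_{r,y}$ be the configuration with a single particle, of species $r$, at $y$. Set
\[
\partial_{r,y}f(\eta)=f(\eta+\one_{r,y})-f(\eta),\qquad [f]=\sum_{r,y}\sup_\eta|\partial_{r,y}f(\eta)|.
\]
An \emph{observable of range $n$} is a function $f$ of $(\eta(x))_{|x|_\infty\le n}$ with $[f]<\infty$. Configurations on $\T_N$ are extended periodically to $\Z^d$. We assume the following.
\begin{itemize}
\item[\textbf{(H1)}] The $a_{s,e}$ are observables of range $R$ with $[a_{s,e}]\le1$, and $a_{s,e}(\eta)=0$ if $\eta_s(0)=0$.
\item[\textbf{(H2)}] Condition \eqref{eq:grad} holds with observables $h_s^{\alpha\beta}$ of range $R$, $[h_s^{\alpha\beta}]\le1$ and $h_s^{\alpha\beta}(0)=0$.
\item[\textbf{(H3)}] Either $d\ge3$, or $m=1$.
\end{itemize}
The bounds by $1$ only normalise $\epsilon$. The positive constants $\epsilon_0$, $N_0$, $C$ and $c_0$ depend on $d$, $m$, $R$ and the $D_s$ only; a subscript indicates any further dependence. By (H1) we have $|a_{s,e}(\eta)|\le\eta_s(0)$. Taking $\epsilon_0\le\frac12\min(1,\min_sD_s)$, we have
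\begin{equation}\label{eq:rates}
\tfrac12D_s\eta_s(x)\le c_j(\eta)\le\tfrac32D_s\eta_s(x)\qquad\text{for }0<\epsilon\le\epsilon_0 .
\end{equation}

\begin{dfntn}
A \emph{stationary state} is a translation invariant probability measure $\mu$ on configurations on $\Z^d$ such that $\mu(|\eta(0)|^2)<\infty$ and $\mu(Lf)=0$ for every observable $f$. By the ergodic theorem, the averages of $\eta$ over large cubes converge in $L^2(\mu)$ to a limit $\hat\rho(\eta)$. We say that $\mu$ has \emph{density} $\rho$ if $\hat\rho=\rho$ almost surely.
\end{dfntn}

Our first result provides the states in terms of which the macroscopic equation is written.

\begin{thrm}\label{thm:stat}
Assume (H1)--(H3) and $0<\epsilon\le\epsilon_0$. For each $\rho\in[0,\infty)^m$ there is exactly one stationary state $\mu_\rho$ of density $\rho$. Every stationary state $\mu$ is the mixture $\int\mu_{\hat\rho(\eta)}\,\mu(d\eta)$. Moreover $|\mu_\rho(f)-\mu_{\rho'}(f)|\le C[f]\,|\rho-\rho'|$ for every observable $f$.
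\end{thrm}

If some components of $\rho$ are negative, we define $\mu_\rho$ by replacing them with zero. On $\T^d=\R^d/\Z^d$ consider
\begin{equation}\label{eq:pde}
\partial_tu_s=D_s\Delta u_s+\epsilon\sum_{\alpha,\beta}\partial_\alpha\partial_\beta\,\Phi_s^{\alpha\beta}(u),\qquad
\Phi_s^{\alpha\beta}(\rho)=\mu_\rho(h_s^{\alpha\beta}).
\end{equation}
This is a system with small cross-diffusion, with diffusion tensor $D_s\delta_{sr}\delta_{\alpha\beta}+\epsilon\,\partial_r\Phi_s^{\alpha\beta}(u)$. For $u^0\in L^2(\T^d)$ it has a unique solution in $C([0,\infty);H^{-1})\cap L^2_{\rm loc}([0,\infty);L^2)$, see Lemma \ref{lem:pde}.

Let $\eta_t$ be the process on $\T_N$. For $z\in\T^d$ and an observable $f$ put
\[
\pi^N_t(z)=\eta_{N^2t}(\lfloor Nz\rfloor),\qquad f^N(t,z)=\E f\big(\tau_{\lfloor Nz\rfloor}\eta_{N^2t}\big).
\]
The main result is a stability estimate between the particle system and \eqref{eq:pde}.

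\begin{thrm}\label{thm:hydro}
Assume (H1)--(H3), $0<\epsilon\le\epsilon_0$ and $N\ge N_0$. Let $\eta_0$ be any configuration on $\T_N$, let $u$ solve \eqref{eq:pde} with datum $u^0\in L^2(\T^d;[0,\infty)^m)$, and set
\[
M^2=1+\|\pi_0^N\|_{L^2}^2,\qquad \Theta=\|\pi_0^N-u^0\|_{H^{-1}}+MN^{-1/16}.
\]
Then for all $t\ge0$, all $\varphi\in H^1(\T^d;\R^m)$ and all observables $f$ of range at most $N^{15/16}$,
\begin{align}
\E\Big|\int_{\T^d}\varphi\cdot\big(\pi^N_t-u(t)\big)\Big|&\le C\|\varphi\|_{H^1}\,\Theta,\label{eq:main1}\\
\big\|f^N-\mu_u(f)\big\|_{L^2((t,t+1)\times\T^d)}&\le C[f]\,\Theta.\label{eq:main2}
\end{align}
\end{thrm}

In particular, $\Theta\to0$ as $N\to\infty$ whenever $\pi_0^N\rightharpoonup u^0$ weakly in $L^2$. Estimate \eqref{eq:main1} is then the hydrodynamic limit, and \eqref{eq:main2} is local equilibrium.

Let $\nu_\rho$ be the law of independent Poisson occupation numbers with means $\rho$. The mean-field closure replaces $\mu_\rho$ by $\nu_\rho$.

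\begin{crllr}\label{cor:mf}
Under the same assumptions, $|\mu_\rho(f)-\nu_\rho(f)|\le C_f(1+|\rho|)\,\epsilon\log(1/\epsilon)$ for every observable $f$. Moreover, \eqref{eq:main1} holds for the solution of the mean-field equation, with $\Theta$ replaced by
\[
\Theta+(1+\|u^0\|_{H^{-1}})\,\epsilon^2\log(1/\epsilon).
\]
\end{crllr}

The proof estimates the derivative of the semigroup with respect to the initial configuration. This strategy goes back to Fritz \cite{Fritz} for Ginzburg--Landau models, and contraction arguments underlie \cite{FS,CDS,MM}. Here we have no pathwise contraction, since one extra particle changes the jumps of its neighbours. The new point is Lemma \ref{lem:key}: for a suitable quadratic form, this effect is absorbed, at every configuration, by the carr\'e du champ of the response itself. The computation is in the spirit of Bakry and \'Emery \cite{BE}. Unlike the discrete Bochner identity of \cite{BCDP}, it involves no reference measure.

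\begin{rmrk}
We do not treat non-gradient systems, such as the size-exclusion and hard-sphere examples of \cite{ABC}. Mixtures in dimensions one and two also remain open: (H3) enters only in \eqref{eq:trace}, where for $m\ge2$ we use the transience of the random walk. We do not expect the exponent $1/16$ to be optimal.
\end{rmrk}

\section{Proof of Theorems \ref{thm:stat} and \ref{thm:hydro}}

Let $P_t$ be the semigroup on $\T_N$. It acts on arbitrary functions, since only finitely many configurations have a given number of particles. A \emph{field} is a map $\T_N\to\R^m$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $\ell^2$ norm and product, and $|x|$ for the graph distance of a site to $0$. The forward and backward differences are $\nabla_\alpha$ and $\nabla_\alpha^-$, and $\nabla^2=(\nabla_\alpha\nabla_\beta)$. Throughout, $T\ge1$, $N\ge N_0$, and
\[
\kappa=1/16,\qquad \ell_N=N^{1-\kappa}.
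\]

For $j=(s,x,e)$ put $a_j(\eta)=a_{s,e}(\tau_x\eta)$, and $\nabla_jg=g_s(x+e)-g_s(x)$ for a field $g$. Let $\delta_jU(\eta)=U(\eta^j)-U(\eta)$, with $\delta_jU(\eta)=0$ if $\eta_s(x)=0$. The \emph{response} of $U$ is the field $v=\partial U$ given by $v_r(y)=\partial_{r,y}U$; it depends on $\eta$. Since $\eta^j+\one_{s,x}=\eta+\one_{s,x+e}$,
\begin{equation}\label{eq:jump}
\delta_jU=\nabla_jv-\delta_jv_s(x)\qquad\text{if }\eta_s(x)\ge1 .
\end{equation}
By \eqref{eq:grad} and a summation by parts, every field $g$ satisfies
\begin{equation}\label{eq:sbp}
\sum_ja_j(\eta)\nabla_jg=\sum_{s,x,\alpha,\beta}h_s^{\alpha\beta}(\tau_x\eta)\,\nabla_\beta^-\nabla_\alpha g_s(x).
\end{equation}
Consequently
\begin{equation}\label{eq:Leta}
L\eta_s(x)=D_s\Delta\eta_s(x)+\epsilon\sum_{\alpha,\beta}\nabla_\alpha^-\nabla_\beta\,h_s^{\alpha\beta}(\tau_x\eta).
\end{equation}

Given a scale $\ell\in[1,N]$, a \emph{weight} is a function $\omega>0$ on $\T_N$ with $|\log\omega(x)-\log\omega(y)|\le|x-y|/\ell$. Set
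\[
\|g\|_\omega^2=\sum_x\omega(x)|g(x)|^2,\qquad Q(g)=\|\nabla g\|_{1/\omega}^2+\ell^{-2}\|g\|_{1/\omega}^2,\qquad
\|\zeta\|_*=\sup_{Q(g)\le1}\langle\zeta,g\rangle .
\]
When $\omega=1$ we write $\|\zeta\|_{-1,\ell}$ for $\|\zeta\|_*$. With $z=(\ell^{-2}-\Delta)^{-1}\zeta$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dual}
\|\zeta\|_*\le\ell\|\zeta\|_\omega,\qquad \|\zeta\|_*^2\le\|\nabla z\|_\omega^2+\ell^{-2}\|z\|_\omega^2 ,
\end{equation}
and the second bound is an equality if $\omega=1$. Let $G_\ell$ be the diagonal value of the kernel of $(\ell^{-2}-\Delta)^{-1}$. By Fourier series, $G_\ell\le C\ell$ in every dimension and $G_\ell\le C$ if $d\ge3$. Applying $|g(x)|^2\le G_\ell(\|\nabla g\|^2+\ell^{-2}\|g\|^2)$ to $\omega^{-1/2}g$, we obtain
\begin{equation}\label{eq:point}
|g(x)|^2\le CG_\ell\,\omega(x)\,Q(g).
\end{equation}

We start with an energy estimate for the response.

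\begin{lmm}\label{lem:key}
Let $\partial_tU_t=LU_t+S_t$ on $[0,T\ell^2]$, let $v_t=\partial U_t$, and put
\[
\cD(v)=\|\nabla^2v\|_{1/\omega}^2+\sum_jc_j\,Q(\delta_jv).
\]
If $\epsilon\le\epsilon_0$, then at every configuration and for all $t\le T\ell^2$,
\[
Q(v_t)+\int_0^tP_{t-\sigma}\cD(v_\sigma)\,d\sigma\le C_T\Big(\sup_\eta Q(v_0)+\int_0^t\sup_\eta\|\partial S_\sigma\|_{1/\omega}^2\,d\sigma\Big).
\]
\end{lmm}

The proof is in Appendix \ref{sec:app}. To use the lemma we must pass from adding one particle to changing the whole configuration. Below, $\nu_\rho$ also denotes the Poisson law whose means are given by a nonnegative field $\rho$.

\begin{lmm}\label{lem:thin}
Suppose that $Q(\partial U)\le1$ at every configuration. Then
\[
|\nu_\rho(U)-\nu_{\rho'}(U)|\le\|\rho-\rho'\|_*,\qquad
|U(\eta)-\nu_\rho(U)|\le\|\eta-\rho\|_*+C\Big(\ell\sum_x\omega(x)|\eta(x)|\Big)^{1/2}.
\]
\end{lmm}

\begin{proof}
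The function $U$ has bounded increments, and the derivative of $\nu_\rho(U)$ with respect to $\rho_r(y)$ is $\nu_\rho(\partial_{r,y}U)$. This gives the first bound.

For the second, delete each particle of $\eta$ independently with probability $\theta$, and let $\zeta_\theta$ be the configuration of deleted particles. Let $\xi_\theta$ consist of the remaining particles and an independent sample of $\nu_{\theta\rho}$. The derivative of $\E U(\xi_\theta)$ with respect to the survival probability of a particle of species $r$ at $y$ is the expectation of $\partial_{r,y}U(\xi_\theta)$ given that this particle is deleted. Hence
\[
\frac{d}{d\theta}\E U(\xi_\theta)=\E\big\langle\rho-\theta^{-1}\zeta_\theta,\ \partial U(\xi_\theta)\big\rangle .
\]
The entries of $\theta^{-1}\zeta_\theta$ are independent, with means $\eta_r(y)$ and variances at most $\eta_r(y)/\theta$. The norm $\|\cdot\|_*$ is Hilbertian, and $\|\one_{r,y}\|_*^2\le C\ell\,\omega(y)$ by \eqref{eq:point}. The derivative is therefore bounded by $\|\eta-\rho\|_*+C(\theta^{-1}\ell\sum\omega|\eta|)^{1/2}$. Integrate over $\theta\in(0,1)$.
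\end{proof}

Write $f^\eta(t,x)=\E_\eta f(\tau_x\eta_t)$, and let $f^{[\rho]}(t,x)$ be the same expectation when $\eta_0$ has law $\nu_\rho$. For constant $\rho$ it does not depend on $x$, and we denote it by $\phi_N^f(t,\rho)$. The next statement is the microscopic counterpart of continuous dependence on the data.

\begin{prpstn}\label{prop:stab}
If $f$ has range at most $\ell$, then
\begin{align}
\int_0^{T\ell^2}\|f^\eta-f^{[\rho]}\|_\omega^2\,dt&\le C_T[f]^2\Big(\|\eta-\rho\|_*^2+\ell\sum_x\omega(x)|\eta(x)|\Big),\label{eq:stab}\\
\fint_0^{\ell^2}|\phi_N^f(t,\rho)-\phi_N^f(t,\rho')|^2\,dt&\le C[f]^2|\rho-\rho'|^2\qquad\text{for constant }\rho,\rho'.\label{eq:lip}
\end{align}
\end{prpstn}

\begin{proof}
Let $A$ be the left-hand side of \eqref{eq:stab}, and put
\[
\psi=\omega\,(f^\eta-f^{[\rho]}),\qquad F_t=\sum_x\psi(t,x)\,f\circ\tau_x,\qquad U=\int_0^{T\ell^2}P_tF_t\,dt .
\]
Then $U(\eta)-\nu_\rho(U)=A$. By Young's convolution inequality, $\|\partial F_t\|_{1/\omega}\le C[f]\,\|\psi(t)\|_{1/\omega}$. Lemma \ref{lem:key} with $U_0=0$ and $S_t=F_{T\ell^2-t}$ thus gives $Q(\partial U)\le C_T[f]^2A$, and \eqref{eq:stab} follows from Lemma \ref{lem:thin}. For \eqref{eq:lip}, argue in the same way with $\omega=1$ and the first bound of Lemma \ref{lem:thin}.
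\end{proof}

In the next two lemmas $\eta_0$ is deterministic, $M^2=1+N^{-d}\|\eta_0\|^2$, $\bar f=f^{\eta_0}$ and $\bar\eta_t=\E\eta_t$. Part (i) below is a version of the duality estimate of \cite{PS}.

\begin{lmm}\label{lem:apriori}
The following estimates hold.
\begin{enumerate}
\item[(i)] $\int_t^{t+N^2}\E\|\eta_\sigma\|^2d\sigma\le CM^2N^{d+2}$ for all $t\ge0$.
\item[(ii)] $\int_0^{TN^2}\|\tau_b\bar f-\bar f\|^2dt\le C_T[f]^2M^2N^d(|b|^2+N)$ for $b\in\T_N$ and $f$ of range at most $N$.
\item[(iii)] $\Var\langle\eta_t,g\rangle\le C_TMN^{d/2}(N^2\|\nabla g\|^2+\|g\|^2)$ for every field $g$ and $t\le TN^2$.
\item[(iv)] $\fint_0^{TN^2}\E\|\eta_t-\bar\eta_t\|_{-1,\ell}^2\,dt\le C_TM^2\ell^2N^{d-2\kappa}$ for $\ell_N/2\le\ell\le N$.
\end{enumerate}
\end{lmm}

\begin{proof}
(i) The spatial mean of $\eta_t$ is conserved and bounded by $M$. Let $\zeta$ be $\eta$ minus this mean, and $H(\eta)=\langle\zeta,(-\Delta)^{-1}\zeta\rangle\le CN^2\|\zeta\|^2$. This quadratic form is at most $1$ on the increment produced by a jump. By \eqref{eq:Leta}, (H2) and \eqref{eq:rates},
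\[
LH\le-2\min_sD_s\,\|\zeta\|^2+C\epsilon\|\eta\|\,\|\zeta\|+CMN^d\le-c_0\|\zeta\|^2+CM^2N^d .
\]
Gronwall's lemma gives $\E H(\eta_t)\le CM^2N^{d+2}$ for all $t$. Integrating the inequality over $(t,t+N^2)$ proves (i).

(ii) We have $\tau_b\bar f=f^{\tau_b\eta_0}$ and $\|\tau_b\eta_0-\eta_0\|_{-1,N}\le|b|\,\|\eta_0\|$. Compare both $\bar f$ and $\tau_b\bar f$ with $f^{[\eta_0]}$, using \eqref{eq:stab} with $\ell=N$ and $\omega=1$.

(iii) Take $\ell=N$, $\omega=1$ and $U_\sigma=P_\sigma\langle\cdot,g\rangle$, so that $v_0=g$. The variance is $\int_0^tP_{t-\sigma}\big(\sum_jc_j|\delta_jU_\sigma|^2\big)(\eta_0)\,d\sigma$. By \eqref{eq:jump}, \eqref{eq:rates} and \eqref{eq:point},
\[
\sum_jc_j|\delta_jU_\sigma|^2\le C\|\eta\|\,Q(v_\sigma)+CN\,\cD(v_\sigma),
\]
where we bounded $\max_x|\eta(x)|$ by $\|\eta\|$. By Lemma \ref{lem:key} and (i), the variance is at most $C_T(MN^{2+d/2}+N)\,Q(g)$.

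(iv) Split $\eta_t-\bar\eta_t$ into Fourier modes with integer wave vectors $|k|\le n$ and $|k|>n$, where $n=N^{2\kappa}$. Using (iii) for the former, we get
\[
\ell^{-2}\,\E\|\eta_t-\bar\eta_t\|_{-1,\ell}^2\le C_TMN^{d/2}n^{d+2}+C\Big(\frac N{n\ell}\Big)^2\E\|\eta_t\|^2 .
\]
Now $N^{-d/2}n^{d+2}=N^{(2-3d)/8}\le N^{-2\kappa}$ and $N/(n\ell)\le2N^{-\kappa}$, and we conclude by (i).
\end{proof}

We now show that, over a short time, the system behaves near each point as if it had been restarted from a homogeneous Poisson state.

\begin{lmm}\label{lem:two}
Let $\ell_N/2\le\ell\le\ell_N$, and let $f$ have range at most $\ell$. Then
\[
\fint_0^{TN^2}\!\!\fint_0^{\ell^2}N^{-d}\sum_x\big|\bar f(t+\sigma,x)-\phi_N^f(\sigma,\bar\eta_t(x))\big|^2d\sigma\,dt\le C_T[f]^2M^2N^{-2\kappa}.
\]
\end{lmm}

\begin{proof}
Fix $t$ and $y$, and take the weight $\omega_y(x)=\exp(-|x-y|/\ell)$. By the Markov property, $\bar f(t+\sigma,x)=\E f^{\eta_t}(\sigma,x)$. Apply \eqref{eq:stab} with $\eta=\eta_t$ and the constant $\rho=\bar\eta_t(y)$, and take expectations. Then use \eqref{eq:lip} to replace $\bar\eta_t(y)$ by $\bar\eta_t(x)$ in $\phi_N^f$. With the first bound in \eqref{eq:dual}, this gives
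\begin{multline*}
\fint_0^{\ell^2}\sum_x\omega_y(x)\big|\bar f(t+\sigma,x)-\phi_N^f(\sigma,\bar\eta_t(x))\big|^2d\sigma\\
\le C[f]^2\Big(\ell^{-2}\,\E\|\eta_t-\bar\eta_t\|_*^2+\|\bar\eta_t-\bar\eta_t(y)\|_{\omega_y}^2+\ell^{-1}\sum_x\omega_y(x)|\bar\eta_t(x)|\Big).
\end{multline*}
Sum over $y$ and divide by $W=\sum_b\mathrm e^{-|b|/\ell}$. By the second bound in \eqref{eq:dual}, the bracket becomes at most
\[
\ell^{-2}\,\E\|\eta_t-\bar\eta_t\|_{-1,\ell}^2+W^{-1}\sum_b\mathrm e^{-|b|/\ell}\|\tau_b\bar\eta_t-\bar\eta_t\|^2+CMN^d/\ell .
\]
Average in $t$. The first term is controlled by Lemma \ref{lem:apriori}(iv). By Lemma \ref{lem:apriori}(ii), the second contributes at most $C_TM^2N^{d-2}(\ell^2+N)$. All three terms are bounded by $C_TM^2N^{d-2\kappa}$.
\end{proof}

The next lemma says that the size of the system is not felt before time $\ell_N^2$. We identify $\T_N$ with the box $\Lambda_N=\Z^d\cap(-N/2,N/2]^d$. A function of configurations on $\T_N$ then becomes a local function on $\Z^d$, or on any larger torus.

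\begin{lmm}\label{lem:size}
Let $\ell=\ell_N$, let $f$ have range at most $\ell$, and let $U_t=\int_0^tP_\sigma f\,d\sigma$. For $N'\ge N$, constant $\rho$, and any stationary state $\mu$,
\[
\Big|\fint_0^{\ell^2}(\phi_{N'}^f-\phi_N^f)(t,\rho)\,dt\Big|\le C[f]\frac{|\rho|}N,\qquad
\big|\mu(f)-\ell^{-2}\mu(U_{\ell^2})\big|\le C[f]\frac{\mu(|\eta(0)|)}N .
\]
\end{lmm}

\begin{proof}
Apply Lemma \ref{lem:key} with $\omega(x)=\mathrm e^{-|x|/\ell}$ and $S_t=f$. For $t\le\ell^2$ it gives $Q(\partial U_t)\le C[f]^2\ell^2$, and so $|\partial_{r,x}U_t|\le C[f]\ell^2\mathrm e^{-|x|/(2\ell)}$ at every configuration.

Let $L'$ be the generator on $\T_{N'}$ or on $\Z^d$. In $L'U_t$ and $LU_t$, the jumps far from $\partial\Lambda_N$ have the same rates and the same effect. Each of the other jumps adds or removes at most one particle at each of two sites of $\Lambda_N$ with $|x|\ge N/4$. Hence
\[
|(L'-L)U_t|\le C[f]\,\ell^2\mathrm e^{-N^\kappa/8}\sum_{|x|_\infty\le N}|\eta(x)| .
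\]
Under a translation invariant law of mean $\rho$, the expectation of this bound is at most $C[f]|\rho|/N$. For the process $\eta'_t$ on $\T_{N'}$ started from $\nu_\rho$ we have
\[
\frac d{dt}\E U_{\ell^2-t}(\eta_t')=\E(L'-L)U_{\ell^2-t}(\eta_t')-\phi_{N'}^f(t,\rho).
\]
Since $U_t$ is an observable, $\mu(L'U_t)=0$, and so $\frac d{dt}\mu(U_t)=\mu((L-L')U_t)+\mu(f)$. Integrate both identities over $(0,\ell^2)$.
\end{proof}

\begin{lmm}\label{lem:conv}
For each observable $f$ and $\rho\in[0,\infty)^m$, the averages $\Psi_N^f(\rho)=\fint_0^{N^2}\phi_N^f(t,\rho)\,dt$ converge to a limit $\Phi^f(\rho)$, which is $C[f]$-Lipschitz in $\rho$. If $f$ has range at most $\ell_N$, then
\begin{equation}\label{eq:conv}
|\Psi_N^f(\rho)-\Phi^f(\rho)|^2+\fint_0^{\ell_N^2}|\phi_N^f(t,\rho)-\Phi^f(\rho)|^2dt\le C[f]^2(1+|\rho|)^2N^{-2\kappa}.
\end{equation}
\end{lmm}

\begin{proof}
Let $\ell\in[\ell_N/2,\ell_N]$ be at least the range of $f$. Sample $\eta_0$ from $\nu_\rho$, and let $\bar f$ and $\bar\eta$ be the means given $\eta_0$. Then $\E M^2\le C(1+|\rho|)^2$ and $\E\|\eta_0-\rho\|_{-1,N}^2\le C|\rho|N^{d+1}$. By \eqref{eq:stab} at scale $N$, applied to the observables $\eta_s(0)$,
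\begin{equation}\label{eq:flat}
\fint_0^{N^2}N^{-d}\,\E\|\bar\eta_t-\rho\|^2dt\le C|\rho|/N .
\end{equation}
By \eqref{eq:lip} and \eqref{eq:flat}, we may replace $\bar\eta_t(x)$ by $\rho$ in the expectation of the estimate of Lemma \ref{lem:two} with $T=1$. Apply Jensen's inequality in $\eta_0$ and in $t$, noting that $\E\bar f(t+\sigma,x)=\phi_N^f(t+\sigma,\rho)$. Since $|\phi_N^f(t,\rho)-f(0)|\le[f]|\rho|$, the average of $\phi_N^f(t+\sigma,\rho)$ over $t\in(0,N^2)$ differs from $\Psi_N^f(\rho)$ by at most $2[f]|\rho|\ell^2/N^2$. Therefore
\begin{equation}\label{eq:scales}
\fint_0^{\ell^2}|\phi_N^f(\sigma,\rho)-\Psi_N^f(\rho)|^2d\sigma\le C[f]^2(1+|\rho|)^2N^{-2\kappa}.
\end{equation}
If $N\le N'\le2N$, the scale $\ell=\ell_N$ is admissible in \eqref{eq:scales} on both tori. Lemma \ref{lem:size} then gives $|\Psi_N^f-\Psi_{N'}^f|\le C[f](1+|\rho|)N^{-\kappa}$. Summing over dyadic sizes proves the convergence and, with \eqref{eq:scales}, the bound \eqref{eq:conv}. The Lipschitz bound is \eqref{eq:lip} with $\ell=N$.
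\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
\emph{Existence.} Let $\mu_\rho^N$ be the law of $\eta_t$ on $\T_N$, where $\eta_0$ has law $\nu_\rho$ and $t$ is uniform in $(0,N^2)$. It is translation invariant, and its second moments are bounded uniformly in $N$ by Lemma \ref{lem:apriori}(i). Moreover $\mu_\rho^N(f)=\Psi_N^f(\rho)$, and indicators of cylinder sets are observables. By Lemma \ref{lem:conv}, $\mu_\rho^N$ converges weakly to a translation invariant measure $\mu_\rho$ with finite second moments. Expectations of local functions of at most linear growth converge too. Thus $\mu_\rho(f)=\Phi^f(\rho)$, which gives the Lipschitz bound, and
\[
\mu_\rho(Lf)=\lim_{N\to\infty}N^{-2}\big(\phi_N^f(N^2,\rho)-\phi_N^f(0,\rho)\big)=0 .
\]

\emph{Density.} Let $A_n$ denote the average over the cube of radius $n$, and put $f_N(\eta)=|A_\ell\eta(0)-\rho|$ with $\ell=\ell_N$. Then $[f_N]\le m$. By Fourier series, $\|A_\ell\zeta\|\le C\ell^{-1}\|\zeta\|_{-1,\ell}$. Hence translation invariance, Lemma \ref{lem:apriori}(iv) and \eqref{eq:flat} give $\mu_\rho^N(f_N)\le C(1+|\rho|)N^{-\kappa}$. By \eqref{eq:conv}, $\mu_\rho(f_N)\to0$, so $\mu_\rho$ has density $\rho$.

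\emph{Classification.} Let $\mu$ be a stationary state and $f$ an observable. Take $N$ large, $\ell=\ell_N$ and $\omega(x)=\mathrm e^{-|x|/\ell}$. The average $\tilde f$ of $f\circ\tau_x$ over $|x|_\infty\le\ell/2$ has range at most $\ell$, with $[\tilde f]\le[f]$ and $\mu(\tilde f)=\mu(f)$. Let $U=\fint_0^{\ell^2}P_t\tilde f\,dt$. By Lemma \ref{lem:size}, $\mu(U)\to\mu(f)$. By \eqref{eq:stab} and Jensen's inequality, applied to the restriction of $\eta$ to $\Lambda_N$ and the constant $\hat\rho=\hat\rho(\eta)$,
\[
\Big|U(\eta)-\fint_0^{\ell^2}\phi_N^f(t,\hat\rho)\,dt\Big|^2\le C[f]^2\ell^{-d-2}\Big(\|\eta-\hat\rho\|_*^2+\ell\sum_x\omega(x)|\eta(x)|\Big).
\]
Fix $n\ge1$. For $\ell\ge n$ we have $\|g-A_ng\|_{1/\omega}\le Cn\|\nabla g\|_{1/\omega}$, and so
\[
\|\eta-\hat\rho\|_*\le Cn\|\eta\|_\omega+\ell\,\|A_n\eta-\hat\rho\|_\omega .
\]
Averages on $\T_N$ and on $\Z^d$ differ only near $\partial\Lambda_N$, where $\omega$ is exponentially small. The $\mu$-expectation of the right-hand side of the estimate for $U$ thus has upper limit at most $C[f]^2\mu(|A_n\eta(0)-\hat\rho|^2)$ as $N\to\infty$. This tends to $0$ as $n\to\infty$. By \eqref{eq:conv} we conclude that $\mu(f)=\int\Phi^f(\hat\rho(\eta))\,\mu(d\eta)$. This is the mixture formula, and it implies uniqueness.
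\end{proof}

We can now identify the local expectations along the evolution.

\begin{prpstn}\label{prop:loc}
For deterministic $\eta_0$ and $f$ of range at most $\ell_N$,
\[
\fint_0^{TN^2}N^{-d}\sum_x\big|\bar f(t,x)-\Phi^f(\bar\eta_t(x))\big|^2dt\le C_T[f]^2M^2N^{-2\kappa}.
\]
\end{prpstn}

\begin{proof}
We may assume $f(0)=0$, so that $\Phi^f(0)=0$. Let $\ell=\ell_N$. By \eqref{eq:conv} and Lemma \ref{lem:apriori}(i), Lemma \ref{lem:two} remains true with $\Phi^f(\bar\eta_t(x))$ in place of $\phi_N^f(\sigma,\bar\eta_t(x))$. For the observables $\eta_s(0)$ it says that $\bar\eta_{t+\sigma}$ is close to $\bar\eta_t$ in the same norm. As $\Phi^f$ is Lipschitz, we may therefore also replace $\bar\eta_t$ by $\bar\eta_{t+\sigma}$. This bounds the integral over $(\ell^2,TN^2)$. On $(0,\ell^2)$, use \eqref{eq:stab} with $\rho=0$ and $\omega=1$, which gives $\int_0^{\ell^2}(\|\bar f\|^2+[f]^2\|\bar\eta_t\|^2)\,dt\le C[f]^2M^2\ell^2N^d$.
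\end{proof}

The last ingredient is the stability of the limit equation, which uses only that $\Phi$ is Lipschitz.

\begin{lmm}\label{lem:pde}
For $\epsilon\le\epsilon_0$ and $u^0\in L^2(\T^d)$, equation \eqref{eq:pde} has a unique solution $u$ in $C([0,\infty);H^{-1})\cap L^2_{\rm loc}([0,\infty);L^2)$. Let $w$ solve \eqref{eq:pde} with an additional term $\sum_{\alpha,\beta}\partial_\alpha\partial_\beta F_s^{\alpha\beta}$. Then $z=w-u$ satisfies
\[
\|z(t)\|_{H^{-1}}^2+\int_{(t-1)_+}^t\|z\|_{L^2}^2\le C\Big(\mathrm e^{-c_0t}\|z(0)\|_{H^{-1}}^2+\Big|\int_{\T^d}z(0)\Big|^2+\int_0^t\mathrm e^{-c_0(t-\sigma)}\|F(\sigma)\|_{L^2}^2d\sigma\Big).
\]
\end{lmm}

\begin{proof}
The mean of $z$ is conserved. Let $z'$ be $z$ minus its mean. Testing with $(-\Delta)^{-1}z'$ gives
\[
\frac d{dt}\|z'\|_{\dot H^{-1}}^2+2\min_sD_s\,\|z'\|_{L^2}^2\le C\big(\epsilon\|z\|_{L^2}+\|F\|_{L^2}\big)\|z'\|_{L^2}.
\]
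For small $\epsilon_0$ the estimate follows from Young's and Gronwall's inequalities. The same computation for the heat equation shows that freezing the argument of $\Phi$ defines a contraction on $L^2((0,T)\times\T^d)$ for every $T$. This gives existence and uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydro}]
\emph{Bounded times.} Let $w=\E\pi^N$, and let $h^N$ be the field $f^N$ for $f=h_s^{\alpha\beta}$. By \eqref{eq:Leta}, $\partial_tw_s$ equals $D_s\Delta w_s+\epsilon\sum\partial_\alpha\partial_\beta(h^N)_s^{\alpha\beta}$ with the derivatives replaced by difference quotients of step $1/N$. The symbols of the two kinds of second-order operators differ by at most $C|k|^2\min(1,|k|/N)$. Furthermore, $\min(1,|k|/N)^2$ is bounded by a constant times the average of $|\mathrm e^{2\pi ik\cdot b}-1|^2$ over $|b|_\infty\le1/N$. By Lemma \ref{lem:apriori}(ii) with $|b|\le d$, the discretisation error is therefore the Laplacian of a function whose norm in $L^2((0,T)\times\T^d)$ is at most $C_TMN^{-1/2}$. By Proposition \ref{prop:loc}, $h^N-\Phi(w)$ is at most $C_TMN^{-\kappa}$ in the same norm. Lemma \ref{lem:pde} and Proposition \ref{prop:loc} now give
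\begin{equation}\label{eq:mean}
\sup_{t\le T}\|\E\pi_t^N-u(t)\|_{H^{-1}}\le C_T\Theta,\qquad \|f^N-\mu_u(f)\|_{L^2((0,T)\times\T^d)}\le C_T[f]\Theta .
\end{equation}

Let $g(x)$ be the integral of $\varphi$ over the cell $(x+[0,1)^d)/N$. Then $\int\varphi\cdot\pi_t^N=\langle\eta_{N^2t},g\rangle$ and $N^2\|\nabla g\|^2+\|g\|^2\le CN^{-d}\|\varphi\|_{H^1}^2$. By duality, for $\ell\le N$, the squared $H^{-1}$ norm of the step function associated with a field $\zeta$ is at most $CN^{-d}\ell^{-2}\|\zeta\|_{-1,\ell}^2$. Parts (iii) and (iv) of Lemma \ref{lem:apriori} thus yield
\begin{equation}\label{eq:fluct}
\sup_{t\le T}\Var\int_{\T^d}\varphi\cdot\pi_t^N\le C_TMN^{-d/2}\|\varphi\|_{H^1}^2,\qquad
\int_0^T\E\|\pi_t^N-\E\pi_t^N\|_{H^{-1}}^2dt\le C_TM^2N^{-2\kappa}.
\end{equation}
This proves the theorem on bounded time intervals.

\emph{Large times.} Let $M_t^2=1+\|\pi_t^N\|_{L^2}^2$. By Lemma \ref{lem:apriori}(i), $\int_t^{t+1}\E M_\sigma^2\,d\sigma\le CM^2$ for all $t$. Put
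\[
I(t)=\int_t^{t+1}\E\|\pi_\sigma^N-u(\sigma)\|_{H^{-1}}^2\,d\sigma .
\]
For $\sigma\in(t,t+1)$, let $u^\sigma$ be the solution of \eqref{eq:pde} that equals $\pi_\sigma^N$ at time $\sigma$. The mean of $\pi_\sigma^N-u(\sigma)$ is independent of $\sigma$ and at most $C\Theta$. On the interval $(t+T,t+T+1)$, compare $u$ with $u^\sigma$ by Lemma \ref{lem:pde}. Compare $u^\sigma$ with $\pi^N$ by the Markov property, \eqref{eq:mean} and \eqref{eq:fluct}. Averaging over $\sigma$ gives
\[
I(t+T)\le C\mathrm e^{-c_0T}I(t)+C_T\Theta^2 .
\]
Fix $T$ so that $C\mathrm e^{-c_0T}\le1/2$. Since $I\le C\Theta^2$ on $[0,T]$, we obtain $\sup_tI(t)\le C\Theta^2$. Finally, for $t\ge1$, apply the result for bounded times to the process restarted at $\sigma\in(t-1,t)$, and average over $\pi^N_\sigma$ and $\sigma$. This gives \eqref{eq:main1} and \eqref{eq:main2}.
\end{proof}

\section{Comparison with the mean-field model}

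We now measure the error made by the closure. For Example \ref{ex:skt}, Corollary \ref{cor:mf} says that \eqref{eq:skt} describes the particle system up to $O(\epsilon^2\log(1/\epsilon))$ as $N\to\infty$, uniformly in time.

\begin{proof}[Proof of Corollary \ref{cor:mf}]
Let $L^0$ and $P_t^0$ correspond to $\epsilon=0$, and let $p_t^s$ be the transition kernel of one particle of species $s$ on $\T_N$. For $t\le N^2$ we have the standard bounds
\[
\|\nabla^kp_t^s\|_{\ell^1}\le C(1+t)^{-k/2}\quad(k=1,2),\qquad \|p_t^s\|_{\ell^\infty}\le C(1+t)^{-1/2}.
\]
Let $v=\partial P_t^0f$. Since an added particle moves independently of the others,
\[
v_s(x)=\sum_yp_t^s(y-x)\,P_t^0(\partial_{s,y}f),
\]
where $y$ runs over the finitely many sites on which $f$ depends. The same argument applies to the particle moved by $j=(s,x,e)$, and gives
\[
|\delta_jv_s(x)|\le2[f]\sum_{y,y'}p_t^s(y-x)\,|p_t^s(y'-x-e)-p_t^s(y'-x)| ,
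\]
with $y,y'$ in the same finite set. Hence
\[
\sum_x\sup_\eta|\nabla^2v(x)|+\sum_{j=(s,x,e)}\sup_\eta|\delta_jv_s(x)|\le\frac{C_f}{1+t}.
\]
By \eqref{eq:jump} and \eqref{eq:sbp},
\[
(L-L^0)P_t^0f=\epsilon\sum_{s,x,\alpha,\beta}h_s^{\alpha\beta}(\tau_x\eta)\nabla_\beta^-\nabla_\alpha v_s(x)-\epsilon\sum_{j=(s,x,e)}a_j\,\delta_jv_s(x).
\]
Under a translation invariant law of mean $\rho$, the expectations of $|h_s^{\alpha\beta}|$ and $|a_j|$ are at most $C|\rho|$. As $\nu_\rho$ is invariant for $P_t^0$, Duhamel's formula gives, for $t\le N^2$,
\[
|\phi_N^f(t,\rho)-\nu_\rho(f)|=\Big|\int_0^t\nu_\rho\big(P_\sigma(L-L^0)P^0_{t-\sigma}f\big)\,d\sigma\Big|\le C_f\,\epsilon|\rho|\log N .
\]
Average in $t$, use \eqref{eq:conv}, and choose $N=\lceil C_f\,\epsilon^{-16}\rceil$. This proves the first assertion.

The map $\rho\mapsto\nu_\rho(h_s^{\alpha\beta})$ is Lipschitz with constant at most $1$. The mean-field equation thus has a unique solution $w$ with datum $u^0$, as in Lemma \ref{lem:pde}. Comparing $w$ with the zero solution gives $\int_t^{t+1}\|w\|_{L^2}^2\le C\|u^0\|_{H^{-1}}^2$ for all $t$. By the first assertion, whose constant depends on $f$ only through its range and $[f]$, the function $w$ solves \eqref{eq:pde} with an additional term such that $|F|\le C(1+|w|)\,\epsilon^2\log(1/\epsilon)$. Lemma \ref{lem:pde} gives
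\[
\sup_{t\ge0}\|w(t)-u(t)\|_{H^{-1}}\le C(1+\|u^0\|_{H^{-1}})\,\epsilon^2\log(1/\epsilon),
\]
and we conclude by \eqref{eq:main1}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:key}}\label{sec:app}

We first derive a closed equation for the response. All the quantities in it are evaluated at the same configuration.

\begin{lmm}\label{lem:comm}
Let $v=\partial U$. Then
\[
\partial_{r,y}LU=Lv_r(y)+D_r\Delta v_r(y)+\epsilon\cR_r(y),
\]
where $L$ acts on the configuration, $\Delta$ acts on $y$, and
\[
\cR_r(y)=\sum_{s,x,\alpha,\beta}\partial_{r,y}(h_s^{\alpha\beta}\circ\tau_x)\,\nabla_\beta^-\nabla_\alpha v_s(x)+\sum_{j=(s,x,e)}(\partial_{r,y}a_j)\,\delta_j\big(v_r(y)-v_s(x)\big).
\]
Moreover, $\|\cR\|_{1/\omega}^2\le C\cD(v)$.
\end{lmm}

\begin{proof}
From \eqref{eq:L},
\[
\partial_{r,y}LU(\eta)=Lv_r(y)+\sum_j\partial_{r,y}c_j(\eta)\,\delta_jU(\eta+\one_{r,y}).
\]
We claim that, whenever $\partial_{r,y}c_j(\eta)\ne0$,
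\begin{equation}\label{eq:shift}
\delta_jU(\eta+\one_{r,y})=\nabla_jv+\delta_j\big(v_r(y)-v_s(x)\big),\qquad j=(s,x,e).
\end{equation}
If $(s,x)=(r,y)$, both sides equal $U(\eta+\one_{s,x+e})-U(\eta+\one_{s,x})$. Otherwise $\eta_s(x)\ge1$, by (H1). The left-hand side is then $\delta_jU+\delta_jv_r(y)$, and \eqref{eq:jump} proves the claim.

Insert \eqref{eq:shift}. The part $D_s\eta_s(x)$ of the rate contributes only for $(s,x)=(r,y)$, and gives $D_r\Delta v_r(y)$. For the part $\epsilon a_j$, apply \eqref{eq:sbp} at $\eta+\one_{r,y}$ and at $\eta$, both times with the same field $g=v(\eta)$. This gives the formula for $\cR$.

The coefficients in $\cR_r(y)$ are bounded by $1$ and vanish unless $|x-y|_\infty\le R$. For such $x$ and $y$,
\begin{equation}\label{eq:trace}
\omega(y)^{-1}\big|\delta_jv_r(y)-\delta_jv_s(x)\big|^2\le C\,Q(\delta_jv).
\end{equation}
Indeed, if $d\ge3$, this is \eqref{eq:point} for the field $\delta_jv$, with $G_\ell\le C$. If $m=1$, the difference is a sum of at most $dR$ entries of $\nabla\delta_jv$. Finally, $\delta_jv=0$ unless $\eta_s(x)\ge1$, in which case $c_j\ge D_s/2$. Hence
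\[
\|\cR\|_{1/\omega}^2\le C\|\nabla^2v\|_{1/\omega}^2+C\sum_jc_jQ(\delta_jv).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Let $Q(\cdot,\cdot)$ be the bilinear form associated with $Q$. We have $|\nabla(1/\omega)|\le C/(\ell\omega)$. Summation by parts and Young's inequality therefore give, for scalar functions $g,g'$ on $\T_N$,
\begin{align}
Q(g,\Delta g)&\le-\tfrac12\|\nabla^2g\|_{1/\omega}^2+C\ell^{-2}Q(g),\label{eq:el1}\\
|Q(g,g')|&\le C\big(\|\nabla^2g\|_{1/\omega}+\ell^{-1}Q(g)^{1/2}\big)\|g'\|_{1/\omega}.\label{eq:el2}
\end{align}
Since $Q$ is quadratic, $LQ(v)=2Q(v,Lv)+\sum_jc_jQ(\delta_jv)$. By Lemma \ref{lem:comm},
\[
(\partial_t-L)Q(v_t)=2\sum_sD_s\,Q(v_{t,s},\Delta v_{t,s})-\sum_jc_jQ(\delta_jv_t)+2Q(v_t,\epsilon\cR+\partial S_t),
\]
where $v_{t,s}$ is the component of species $s$. By \eqref{eq:el1}, the first two terms are at most $-2c_0\cD(v_t)+C\ell^{-2}Q(v_t)$. By \eqref{eq:el2} and the bound on $\cR$, the last one is at most
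\[
\big(C\epsilon+\tfrac12c_0\big)\cD(v_t)+C\ell^{-2}Q(v_t)+C\|\partial S_t\|_{1/\omega}^2 .
\]
Choose $\epsilon_0$ so that $C\epsilon_0\le c_0/2$. Then, at every configuration,
\[
(\partial_t-L)Q(v_t)+c_0\cD(v_t)\le C\ell^{-2}Q(v_t)+C\|\partial S_t\|_{1/\omega}^2 .
\]
Differentiate $\mathrm e^{-C\sigma/\ell^2}P_{t-\sigma}Q(v_\sigma)$ in $\sigma$, use this inequality, and integrate over $(0,t)$. As $P_{t-\sigma}$ is a Markov operator and $t\le T\ell^2$, the estimate follows.
\end{proof}

\end{document}
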